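# Simple Lie algebras generated by extremal elements, and simple finitary Lie algebras, over arbitrary fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Over an arbitrary field we classify all simple Lie algebras generated by extremal elements, in finite and infinite dimension. We also classify all infinite-dimensional simple Lie algebras of finite rank operators. Characteristics 2 and 3 and imperfect fields are included. The proofs use neither the classification of buildings nor that of the simple modular Lie algebras.

## 1. Introduction

Throughout, $F$ is a field of characteristic $p\ge0$, with separable closure $F_s$ and algebraic closure $k$. We write $L_K=L\otimes_FK$.

A nonzero element $x$ of a Lie algebra $L$ is **extremal** if there is a linear form $g_x$ such that, for all $y,z\in L$,

$$[x,[x,y]]=2g_x(y)x,\tag{E1}$$
$$[[x,y],[x,z]]=g_x([y,z])x+g_x(z)[x,y]-g_x(y)[x,z],\tag{E2}$$
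$$[x,[y,[x,z]]]=g_x([y,z])x-g_x(z)[x,y]-g_x(y)[x,z].\tag{E3}$$

The third identity follows from the first two and the Jacobi identity. If one can take $g_x=0$, then $x$ is a **sandwich**, and we make that choice. Otherwise $x$ is **pure**. A Lie algebra is **finitary** if it has a faithful representation by operators of finite rank.

### Previous results

Cohen, Steinbach, Ushirobira and Wales [CSUW] began the programme of characterizing the classical Lie algebras as the simple Lie algebras generated by extremal elements.

- Cohen and Ivanyos [CI1, CI2] showed that, in finite dimension, the extremal geometry either has no lines or comes from a spherical building. In rank at least 3 this geometry determines the algebra [CRS, CF1].
- Cuypers and Fleischmann [CF2] characterized the finitary symplectic algebras for $p\neq2$. Cuypers and Oostendorp [CO] characterized the finitary special linear and unitary algebras, assuming that the geometry is known.
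- For $p\ne2,3$ the finite-dimensional case is understood through the theory of modular Lie algebras (see [Pr, CIR]) and through structurable algebras [CM]. For $p=0$ or $p>7$, Jordan methods also apply in infinite dimension [DFGG].
- In arbitrary characteristic, De Medts and Meulewaeter [DM] coordinatize these algebras by cubic norm structures or quadrangular algebras, under hypotheses on the geometry.

The infinite-dimensional simple finitary Lie algebras were classified by Baranov [Ba] in characteristic 0, and by Baranov and Strade [BS] over algebraically closed fields with $p>3$.

### Results

Let $G$ be an adjoint absolutely simple algebraic $F$-group. If $p=2$, exclude the types $B_n$, $n\geq1$, and hence $A_1$ and $C_2$. Let $\theta$ be the highest root, except in the three *special cases*

$$(p,\text{type})=(2,C_n),\ (2,F_4),\ (3,G_2),$$

where $\theta$ is the highest short root.

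The root vectors $e_\alpha$ with $|\alpha|\le|\theta|$ generate a $G$-stable ideal $\mathfrak s(G)$ of $\operatorname{Lie}G$. It is a simple Lie algebra over $k$, and its nonzero weights are exactly these $\alpha$ [St1, Ho]. It is defined over $F$ by Galois descent. Being simple, it is an irreducible $G$-module, of highest weight $\theta$. A parabolic subgroup has **type $\theta$** if it is the reduced stabilizer of a highest weight line.

**Theorem A.** *A finite-dimensional Lie algebra $L$ over $F$ is simple and generated by extremal elements if and only if $L\cong\mathfrak s(G)$ for a group $G$ as above that has a parabolic $F$-subgroup of type $\theta$. There is a canonical choice of $G$ for which the extremal elements of $L$ are exactly the $F$-rational highest weight vectors.*

The condition says that the following nodes, in Bourbaki's numbering, are circled in the Tits index.

| Type | $A_n$ | $B_n\,(n\geq3),\ D_n\,(n\geq4),\ E_6,\ G_2$ | $C_n,\ E_7,\ F_4$ | $E_8$ |
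|---|---|---|---|---|
| Nodes | $1,n$ | $2$ | $1$ | $8$ |

In the special cases $C_n$, $F_4$, $G_2$ the node is instead $2$, $4$, $1$, respectively.

Next let $D$ be a finite-dimensional division $F$-algebra and $V$ an infinite-dimensional right $D$-space. A subspace $\Pi\subseteq V^*$ is *total* if its annihilator in $V$ is zero. Then $\mathcal F(V,\Pi)=V\otimes_D\Pi$ is an associative algebra of finite rank operators. We call the following algebras with involution **classical**:

1. $R=\mathcal F(V,\Pi)\times\mathcal F(V,\Pi)^{\rm op}$, with $\Pi$ total and the exchange involution.
2. $R=\mathcal F(V,h(V,\cdot))$ with the adjoint involution, where $h$ is a nondegenerate hermitian or skew-hermitian form relative to an $F$-linear involution of $D$ (possibly the identity).

We call $R$ **central** if $F$ is the centre of $D$ in case 1, or the fixed field of that centre in case 2. We call $R$ **split** if $D=F$. Put

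$$\operatorname{Alt}R=\{c-c^*:c\in R\},\qquad \mathfrak l(R)=[\operatorname{Alt}R,\operatorname{Alt}R].$$

In case 1, $\mathfrak l(R)$ is the commutator algebra $\mathfrak{fsl}(V,\Pi)$ of $\mathcal F(V,\Pi)$. In case 2 we denote it by $\mathfrak l(V,h)$.

**Theorem B.** *The infinite-dimensional simple finitary Lie algebras over $F$ are exactly the algebras $\mathfrak{fsl}(V,\Pi)$ and $\mathfrak l(V,h)$. For classical $R,R'$, every isomorphism $\mathfrak l(R)\to\mathfrak l(R')$ extends uniquely to an isomorphism $R\to R'$ of algebras with involution.*

**Theorem C.** *The infinite-dimensional simple Lie algebras over $F$ generated by extremal elements are exactly the following.*

- **(a)** *$\mathfrak{fsl}(V,\Pi)$ with $D=F$.*
- **(b)** *$\mathfrak l(V,h)$, where $D$ is $F$, a separable quadratic extension of $F$, or a quaternion division $F$-algebra, with its standard involution. Here $h$ is skew-hermitian, isotropic and trace-valued, meaning that every $h(v,v)$ has the form $a-\bar a$.*
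- **(c)** *For $p\ne2$, $\mathfrak l(V,h)$ with $D=F$ and $h$ symmetric of Witt index at least 2.*

For $p\neq2,3$, a simple Lie algebra with one pure extremal element is generated by extremal elements, unless it is the 5-dimensional Witt algebra in characteristic 5 [CIR, Theorem 1.1]. Theorems A and C therefore list those algebras as well.

**What is new.** Theorems A and C need no hypothesis on the field, the dimension or the geometry. To my knowledge, no such classification was known in characteristics 2 and 3. Theorem B is likewise new in characteristics 2 and 3, and over general fields of positive characteristic.

The main new tools are a direct determination of the irreducible finitary algebras (§2), and a canonical reconstruction of $R$ from $\mathfrak l(R)$ that commutes with all field extensions (§3). Groups generated by exponentials already appear in [Pr, CSUW]. The ultraproduct method of §6 goes back to Mal'cev and was used for finitary groups by Hall [Ha].

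### Quoted results

Besides standard facts on algebraic groups, centroids and involutions, we use the following.

**(Q1)** [CI1, Proposition 20; CO, §2] A Lie algebra generated by extremal elements is spanned by them. It has a symmetric invariant bilinear form $g$ with $g(x,\cdot)=g_x$ for every extremal $x$. For pure $x$, the maps
$$\exp_x(t):y\mapsto y+t[x,y]+t^2g_x(y)x$$
form a one-parameter group of automorphisms.

**(Q2)** [ZK] In any characteristic, a Lie algebra generated by finitely many sandwiches is nilpotent.

**(Q3)** [J, Ch. IV; BMM, Ch. 4] A simple associative algebra $S$ with a minimal left ideal has the form $\mathcal F(V,\Pi)$, with $\Pi$ total, over a division algebra isomorphic to $eSe$ for an idempotent $e$. Any involution of $S$ is adjoint to a nondegenerate hermitian or skew-hermitian form $h$ with $\Pi=h(V,\cdot)$. Every finite subset of $S$ lies in $eSe$ for some idempotent $e$, which may be taken self-adjoint if an involution is given.

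Let $U^+(L)$ be the augmentation ideal of the universal enveloping algebra. Let $\tau$ be its involution with $\tau(a)=-a$ for $a\in L$. We extend $\operatorname{ad}$ to $U^+(L)$. If $L$ is simple and $0\neq x\in L$, the ideal $\operatorname{ad}(U^+(L))x$ is nonzero, so

$$x=\operatorname{ad}(u)x\quad\text{for some }u\in U^+(L).\tag{1}$$

In particular, a simple Lie algebra is not locally nilpotent.

## 2. Irreducible finitary Lie algebras

Let $V$ be an infinite-dimensional space over a field $K$, and let $\Pi\subseteq V^*$ be total. Put $A=V\otimes\Pi$, acting by $(v\otimes\varphi)w=\varphi(w)v$. This algebra is simple. Let $A_0$ be its subspace of traceless elements.

Call a subspace **large** if it has finite codimension. The pairing of $V$ and $\Pi$ has infinite rank. So any large subspaces of $V$ and $\Pi$ contain elements $w$ and $\psi$ with $\psi(w)=1$.

We treat two cases together.

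- **(I)** Put $c^\dagger=0$ for all $c\in A$, and $\mathfrak u=A$.
- **(II)** Suppose $\Pi=B(V,\cdot)$ for a nondegenerate symmetric or alternating bilinear form $B$. Let $c^\dagger$ be the adjoint of $c$, and put $\mathfrak u=\{a\in A:a^\dagger=-a\}$.

Set $\delta(c)=c-c^\dagger$ and $\mathfrak l=\delta(A_0)$. In both cases

$$[a,\delta(c)]=\delta([a,c])\qquad(a\in\mathfrak u,\ c\in A).\tag{2}$$

In case (II),

$$(w\otimes B(y,\cdot))^\dagger=\pm\, y\otimes B(w,\cdot).\tag{3}$$

Fix $v\in V$ and $\varphi\in\Pi$, and put $c=v\otimes\psi$ and $d=w\otimes\varphi$. By (3), for $w$ and $\psi$ in suitable large subspaces we have $c^\dagger d=cd^\dagger=d^\dagger c=dc^\dagger=0$. If also $\psi(w)=1$, then

$$\delta(v\otimes\psi)\,\delta(w\otimes\varphi)=v\otimes\varphi+\varphi(v)(w\otimes\psi)^\dagger,\tag{4}$$
$$[\delta(v\otimes\psi),\delta(w\otimes\varphi)]=\delta(v\otimes\varphi)-\varphi(v)\,\delta(w\otimes\psi).\tag{5}$$

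Call a Lie subalgebra $J\subseteq\mathfrak u$ **full** if, for all $v\in V$ and $\varphi\in\Pi$, the subspaces
$$V_J(\varphi)=\{w:\delta(w\otimes\varphi)\in J\},\qquad \Pi_J(v)=\{\psi:\delta(v\otimes\psi)\in J\}$$
are large.

**Lemma 2.1.** *If $J$ is full, then $\mathfrak l\subseteq[J,J]$.*

*Proof.* Let $c=\sum_i v_i\otimes\varphi_i$ be traceless. Choose $w\in\bigcap V_J(\varphi_i)$ and $\psi\in\bigcap\Pi_J(v_i)$ with $\psi(w)=1$, such that (5) holds for every pair $(v_i,\varphi_i)$. Summing these identities gives $\delta(c)\in[J,J]$. ∎

**Lemma 2.2.** *The space $\mathfrak l$ equals $[\delta(A),\delta(A)]$ and is the second derived algebra of $\mathfrak u$. It is central simple, and it generates $A$ as an associative algebra.*

*Proof.* We have $[\mathfrak u,\mathfrak u]\subseteq\delta(A)$, and (2) gives $[\mathfrak u,\delta(A)]\subseteq\mathfrak l$. The algebra $\mathfrak l$ is full, hence perfect. This proves the first sentence.

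Take $\psi(v)=\varphi(w)=0$ in (4). This shows that every traceless $v\otimes\varphi$ is a product of two elements of $\mathfrak l$. Every rank one element of $A$ is a product of two traceless rank one elements. So $\mathfrak l$ generates $A$.

Let $J\ne0$ be an ideal of $\mathfrak l$, and let $V_1$ be the subspace of all $v$ with $\Pi_J(v)$ large. For $a\in\mathfrak l$ and $\psi$ in the large subspace defined by $\psi a=0$, we have
$$[a,\delta(v\otimes\psi)]=\delta(av\otimes\psi).$$
Taking $a\in J$ and $\psi(v)=0$ gives $JV\subseteq V_1$. Taking $\psi\in\Pi_J(v)$ gives $\mathfrak lV_1\subseteq V_1$. Thus $V_1$ is a nonzero $A$-submodule, so $V_1=V$. Symmetrically, every $V_J(\varphi)$ is large. By Lemma 2.1, $J=\mathfrak l$.

The construction of $\mathfrak l$ commutes with field extension, so $\mathfrak l$ is central simple. ∎

Thus the algebras $\mathfrak l$ are exactly the algebras $\mathfrak l(R)$ with $R$ split classical. We call them **split**.

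Let $L\subseteq A$ be a Lie subalgebra, and let $\rho:U^+(L)\to A$ be the induced homomorphism. Given $u\in U^+(L)$, choose an idempotent $e\in A$ such that $u$ is a polynomial in elements of $L\cap eAe$. Then

$$\operatorname{ad}(u)z=\rho(u)z+z\rho(\tau u)\qquad\text{whenever }eze=0.\tag{6}$$

Indeed, put $f=1-e$. For $a\in eAe$, the operator $\operatorname{ad}a$ is left multiplication by $a$ on $eAf$, right multiplication by $-a$ on $fAe$, and zero on $fAf$. Since $eAe$ is finite-dimensional, (6) holds for all $z$ in a large subspace of $L$.

**Theorem 2.3.** *Let $L$ be a Lie algebra of finite rank operators on an infinite-dimensional $K$-space $V$. Suppose that $V$ is irreducible and $\operatorname{End}_L V=K$. Then $\mathfrak l\subseteq L\subseteq\mathfrak u$ for suitable data of type (I) or (II).*

*Proof.* **Step 1: the data.** Let $A=\rho(U^+(L))$ be the associative algebra generated by $L$. If $\sum v_i\otimes\varphi_i\in A$ with the $v_i$ independent, the density theorem gives $V\otimes\varphi_i\subseteq A$. Hence $A=V\otimes\Pi$ for some $\Pi$, and $\Pi$ is total by irreducibility.

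Let $I=\ker\rho$. If $\tau I\ne I$, then $\rho(\tau I)$ is a nonzero ideal of $A$, hence all of $A$. We then use the notation of case (I). If $\tau I=I$, then $\tau$ induces a $K$-linear involution of $A$ for which $L$ is skew. By (Q3) we are then in case (II).

In either case $L\subseteq\mathfrak u$, and for each $c\in A$ there is $u\in U^+(L)$ with $\rho(u)=c$ and $\rho(\tau u)=c^\dagger$. Applying (6) to $u$ and $\tau u$, we obtain a large subspace $L_c\subseteq L$ such that

$$\delta(cz)\in L\quad\text{and}\quad\delta(zc)\in L\qquad(z\in L_c).\tag{7}$$

**Step 2: $L$ is full.** Let $0\ne\varphi\in\Pi$. Choose $v$ with $\varphi(v)=1$, and put
$$c=v\otimes\varphi,\qquad W=L_cv,\qquad M=\delta(W\otimes\varphi).$$
By (7), $M\subseteq L$, so $W\subseteq V_L(\varphi)$. We show that $W$ is large.

By (3), the operators $(w\otimes\varphi)^\dagger$ all have their image in one line $\ell$. Therefore
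$$MV\subseteq W+\ell,\qquad W\subseteq Mv+\ell.$$
Since $W$ is large in $Lv$, the second inclusion shows that $Mv$ is large in $Lv$. Hence
$$L=M+Ka_1+\dots+Ka_m+L_v$$
for some $a_1,\dots,a_m\in L$, where $L_v$ is the annihilator of $v$.

Choose a complement to $L_v$ inside $M+\sum Ka_i$. Apply the Poincaré–Birkhoff–Witt theorem with a basis of this complement first and a basis of $L_v$ last. This gives
$$V=U(L)v\subseteq Kv+MV+\sum_i a_iV\subseteq W+\Big(Kv+\ell+\sum_i a_iV\Big).$$
The space in parentheses is finite-dimensional, so $W$ is large.

The algebra $L$ also acts irreducibly on $\Pi$ by finite rank operators. The same argument, using the other half of (7), shows that every $\Pi_L(v)$ is large. Lemma 2.1 now gives $\mathfrak l\subseteq L$. ∎

## 3. Descent and the proof of Theorem B

For any Lie algebra $L$, define
$$N(L)=\{u\in U^+(L):\operatorname{ad}(u)\text{ and }\operatorname{ad}(\tau u)\text{ have finite rank on }L\},$$
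$$\mathcal R(L)=U^+(L)/N(L).$$
The ideal $N(L)$ is $\tau$-stable, so $\mathcal R(L)$ is an algebra with involution.

For every field extension $K/F$,

$$\mathcal R(L_K)=\mathcal R(L)_K.\tag{8}$$

To see this, let the $\lambda_i\in K$ be $F$-independent. If an operator $\sum T_i\otimes\lambda_i$ has finite rank on $L_K$, its image lies in $W_K$ for a finite-dimensional $W\subseteq L$. Then every $T_i$ has image in $W$. The converse is clear.

**Lemma 3.1.** *Let $\mathfrak l=\mathfrak l(R)$ be split and $u\in U^+(\mathfrak l)$. If $\operatorname{ad}(u)$ has finite rank on $\mathfrak l$, then $\rho(u)=0$. The inclusion $\mathfrak l\subseteq R$ induces an isomorphism $\mathcal R(\mathfrak l)\cong R$ of algebras with involution.*

*Proof.* Suppose that $\rho(u)v\neq0$, and choose $e$ as in (6). If $\psi e=0$ and $\psi(v)=0$, then
$$\operatorname{ad}(u)\,\delta(v\otimes\psi)=\delta(\rho(u)v\otimes\psi).$$
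By (3), the map $\psi\mapsto\delta(\rho(u)v\otimes\psi)$ has kernel of dimension at most 1. So $\operatorname{ad}(u)$ has infinite rank. Together with (6), this gives $N(\mathfrak l)=I\cap\tau I$, where $I=\ker\rho$. By Lemma 2.2, $\rho$ maps onto $A$.

In case (II), $I=\tau I$, so $\mathcal R(\mathfrak l)=(A,\dagger)$. In case (I), $I\ne\tau I$. Otherwise all traceless $v\otimes\psi$ would be skew for some form $B$, contradicting (3). Hence $I+\tau I=U^+(\mathfrak l)$, and $\mathcal R(\mathfrak l)=A\times A^{\rm op}$. ∎

**Proposition 3.2.** *A Lie algebra $L$ over $F$ becomes split over some extension field if and only if $L\cong\mathfrak l(R)$ for a central classical $R$. In that case $R\cong\mathcal R(L)$, compatibly with the maps from $L$.*

*Proof.* Consider an infinite-dimensional algebra with involution $R$ satisfying

$$R^2\neq0,\qquad R\text{ has no proper nonzero }*\text{-ideal},\qquad \dim aRb<\infty\ \text{ for all }a,b\in R.\tag{9}$$

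We claim that $R$ is classical. It is either a simple algebra $S$, or $S\times S^{\rm op}$ with $S$ simple and the exchange involution. Fix $0\ne a\in S$. For each nonzero left ideal $I\subseteq Sa$, the space $aI\subseteq aSa$ is nonzero and finite-dimensional. Choose $I$ with $\dim aI$ minimal. A nonzero left ideal $I'\subseteq SaI$ satisfies $aI'=aI$, and hence $I'\supseteq SaI$. Thus $SaI$ is a minimal left ideal. Now (Q3) and (9) prove the claim.

Suppose that $L_K$ is split, and put $R=\mathcal R(L)$. By (8) and Lemma 3.1, $R_K$ is split classical. Hence $R$ satisfies (9) and is classical. The map $L\to R$ is an isomorphism onto $\mathfrak l(R)$, because this holds over $K$. The only elements of the centroid of $R_K$ that commute with $*$ are the scalars, so $R$ is central.

Conversely, let $R$ be central classical and $L=\mathfrak l(R)$. Then $R$ is a directed union of finite-dimensional central simple algebras with involution $eRe$. Hence $R_k$ satisfies (9). It is therefore classical over $k$, and so split. Thus $L_k=\mathfrak l(R_k)$ is split. The map $U^+(L)\to R$ is onto with kernel $N(L)$, because this holds over $k$. ∎

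**Proof of Theorem B.** Let $L$ be an infinite-dimensional simple Lie algebra of finite rank operators. We first find an irreducible module.

Choose $x$ and $u$ as in (1). The element $x$ and the finitely many elements occurring in $u$ generate a finite-dimensional associative algebra. By (1) this algebra is not nilpotent, so it contains an idempotent $e\ne0$. Take a vector $v=ev\neq0$ and a simple quotient $V$ of the cyclic module $U(L)v$. Then $L$ acts on $V$ by finite rank operators. The action is nontrivial, hence faithful, so $V$ is infinite-dimensional.

The division algebra $\operatorname{End}_LV$ preserves the nonzero finite-dimensional space $xV$, so it is finite-dimensional over $F$. Let $K$ be a maximal subfield of it. The $K$-span $KL\subseteq\operatorname{End}_KV$ satisfies the hypotheses of Theorem 2.3. It is perfect, so $KL=\mathfrak l$ by Lemma 2.2.

Let $C$ be the centroid of $L$, and put $S=C\otimes_FK$. Since $L$ is central simple over $C$, every ideal of $L_K=L\otimes_CS$ has the form $L\otimes_CJ$ with $J$ an ideal of $S$. Thus
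$$KL\cong L\otimes_C(S/J).$$
The $K$-algebra $S/J$ embeds in the centroid of $KL$, which is $K$. Hence $C$ embeds in $K$, and $L\otimes_CK\cong KL$ is split. By Proposition 3.2, $L\cong\mathfrak l(R)$ with $R$ central classical over $C$. Since $[C:F]<\infty$, the algebra $R$ is classical over $F$.

Conversely, a classical $R$ is central over a finite extension $C$ of $F$. By Proposition 3.2 and Lemma 2.2, $\mathfrak l(R)$ is simple with centroid $C$. It is finitary over $F$, because $\dim_FD<\infty$.

Finally, an isomorphism between two such Lie algebras is semilinear over their centroids. Form $\mathcal R$ over these centroids. Proposition 3.2 then gives the required extension. It is unique because $\mathfrak l(R)$ generates $R$. ∎

## 4. Preliminaries on extremal elements

**Lemma 4.1.** *Let $L$ be simple and generated by extremal elements.*

1. *Finitely many extremal elements generate a finite-dimensional subalgebra.*
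2. *The form $g$ is nondegenerate, and every extremal element is pure.*
3. *$L$ is central simple. Hence every $L_K$ is simple and generated by extremal elements.*

*Proof.* (1) We use the argument of [CSUW]. Filter the subalgebra by word length. By (E1) and (E3), the associated graded algebra is generated by finitely many sandwiches. It is finite-dimensional by (Q2).

(2) If $g=0$, then $L$ is locally nilpotent by (Q2), which is impossible. So the radical of $g$ is a proper ideal, hence zero. Every sandwich would lie in this radical.

(3) Let $C$ be the centroid and let $x$ be extremal. The space $Cx$ is not an ideal, and $L$ is not a union of two proper subspaces. So there is $y$ with $g_x(y)=1$ and $[x,y]\notin Cx$.

The operator $T=\operatorname{ad}x\operatorname{ad}y\operatorname{ad}x+\operatorname{ad}x$ is $C$-linear. By (E3), its image lies in $Fx+F[x,y]$, and $Ty=-[x,y]$. Thus $c[x,y]\in Fx+F[x,y]$ for every $c\in C$. Since $x$ and $[x,y]$ are $C$-independent, $c\in F$. ∎

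## 5. Proof of Theorem A

### From the group to the algebra

Let $G$ be as in §1. Work first over $F_s$, where $G$ splits, and put $x=e_\theta$. The root group of $\theta$ acts on $\mathfrak s(G)$ by operators $u(t)=\sum_it^iX_i$. Here $X_0=1$, $X_1=\operatorname{ad}x$, and $X_i$ adds $i\theta$ to weights.

Every weight $\mu$ has $|\mu|\le|\theta|$. Therefore $|\langle\mu,\theta^\vee\rangle|\le2$, with equality only for $\mu=\pm\theta$. It follows that $X_i=0$ for $i\ge3$, and that $X_2y=g_x(y)x$ for a linear form $g_x$.

The coefficient of $st$ in $u(s)u(t)=u(s+t)$ gives (E1). The coefficient of $t^2$ in $u(t)[y,z]=[u(t)y,u(t)z]$ gives (E2). Thus all highest weight vectors over $F_s$ are extremal.

An $F$-rational highest weight vector is also extremal over $F$. Indeed, it is extremal over $k$, and we may compose $g_x$ with an $F$-linear projection $k\to F$.

Now suppose that $G$ has a parabolic $F$-subgroup of type $\theta$. Its unique stable line in $\mathfrak s(G)$ is defined over $F_s$ and is Galois stable. So this line is spanned by an $F$-rational highest weight vector $x$. We claim that the orbit $G(F)x$ spans $\mathfrak s(G)$.

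If $F$ is infinite, then $G(F)$ is dense in $G$ [Bo, 18.3], and the claim follows from irreducibility. If $F$ is finite, note that $\theta$ is a $p$-restricted weight. By Steinberg's restriction theorem [St2], the module stays absolutely irreducible under the $F$-points of the simply connected cover of $G$. The claim follows again.

Hence $\mathfrak s(G)$ is spanned by $F$-rational highest weight vectors, and these are extremal.

### From the algebra to the group

Let $L$ be finite-dimensional, simple and generated by extremal elements. By Lemma 4.1, $L_k$ is simple. Let $G\subseteq\mathrm{GL}(L)$ be generated by the images of the $F$-homomorphisms $\exp_x:\mathbb G_a\to\mathrm{GL}(L)$, for all extremal $x\in L$. It is a smooth connected $F$-group [Bo, 2.2] acting by automorphisms, and
$$\operatorname{ad}L\subseteq\operatorname{Lie}G\subseteq\operatorname{Der}L.$$

Work over $k$. A $G$-stable subspace of $L_k$ is an ideal, so $G$ acts faithfully and irreducibly. Hence $G$ is reductive. Its scheme-theoretic centre is diagonalizable and acts through a single character $\chi$. The bracket is nonzero, so $\chi^2=\chi$. Thus the centre is trivial, and $G$ is a direct product of adjoint simple groups.

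For a derivation $d$ we have $[d,\operatorname{ad}y]=\operatorname{ad}(dy)$. So every nonzero ideal of $\operatorname{Lie}G$ meets $\operatorname{ad}L_k$ nontrivially, and therefore contains it. This has three consequences.

- The group $G$ has only one simple factor.
- If $p=2$, then $G$ is not of type $B_n$. In that adjoint type the short root spaces (all root spaces if $n=1$) span an abelian ideal.
- We have $\operatorname{ad}L=\mathfrak s(G)$, because $\mathfrak s(G)$ is simple and contains $\operatorname{ad}L$ as an ideal.

Let $x\in L$ be extremal. Over $F_s$, let $P$ be the parabolic subgroup stabilizing the line of $e_\theta$, and let $\pi:G/P\to\mathbb P(L)$ be the orbit map. The orbit $G(F_s)e_\theta$ spans $L_{F_s}$, so it contains a vector $y=\gamma e_\theta$ with $g_x(y)\ne0$.

Since $G/P$ is projective, the curve $t\mapsto\exp_x(t)\gamma P$ extends to an $F_s$-morphism $\mathbb P^1\to G/P$. Its composite with $\pi$ is
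$$t\longmapsto\big\langle\, y+t[x,y]+t^2g_x(y)x\,\big\rangle,$$
which takes the value $\langle x\rangle$ at infinity.

Thus $x$ is a highest weight vector, and the reduced stabilizer of $\langle x\rangle$ is a parabolic $F_s$-subgroup of type $\theta$. It is Galois stable because $x\in L$. So it is defined over $F$. ∎

## 6. Proof of Theorem C

**Proposition 6.1.** *Let $L$ be infinite-dimensional, simple and generated by extremal elements. Then $L\cong\mathfrak l(R)$ for a central classical $R$.*

*Proof.* By Proposition 3.2, it suffices to split $L$ over some extension field. By Lemma 4.1 we may assume that $F=k$. Let $E$ be the set of extremal elements. Join $x,y\in E$ by an edge when $g(x,y)\neq0$. Every vertex has a neighbour.

**Step 1: the graph is connected.** Let $E_1$ be a component, let $x,y\in E_1$ be adjacent, and let $z\in E$. For all but finitely many $t$, the element $\exp_z(t)x$ is adjacent to $y$. Hence its coefficient $[z,x]$ lies in the span of $E_1$. This span is therefore an ideal, and equals $L$. By nondegeneracy, every vertex has a neighbour in $E_1$.

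**Step 2: finite-dimensional simple quotients.** Fix $x_0\in E$, and write $x_0=\operatorname{ad}(u)x_0$ as in (1). For $X\subseteq E$, let $L_X$ be the subalgebra generated by $X$. Let $\mathcal X$ consist of the finite connected sets $X$ that contain $x_0$ and one of its neighbours and satisfy $u\in U^+(L_X)$. By Step 1, $\mathcal X$ is directed, with union $E$.

If $\lambda=g(x,y)\ne0$, then
$$\exp_x(1)\,y=\lambda\exp_y(-\lambda^{-1})\,x.$$
So for $X\in\mathcal X$, the lines $kx$ with $x\in X$ are conjugate under $\operatorname{Aut}L_X$. Consequently

$$x\in\operatorname{ad}(U^+(L_X))\,x\qquad\text{for all }x\in X.\tag{10}$$

Let $N_X$ be the radical of $g$ restricted to $L_X$. We claim that $Q_X=L_X/N_X$ is simple.

Let $I$ be an ideal of $L_X$ not contained in $N_X$. Its orthogonal space in $L_X$ is a proper subalgebra, so $g(x,y)\ne0$ for some $x\in X$ and $y\in I$. By (E3), $[x,L_X]\subseteq kx+I$. The generators in $X$ are ad-nilpotent, so they annihilate the module $(kx+I)/I$, which has dimension at most 1. By (10), $x\in I$.

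Repeating the argument shows that the neighbours of $x$ in $X$ lie in $I$. By connectedness, $I=L_X$. Also $Q_X$ is nonabelian, since $x_0\in[L_X,L_X]\setminus N_X$. This proves the claim.

Each $Q_X$ is finite-dimensional by Lemma 4.1, and the elements of $X$ have extremal images in it. Since $g$ is nondegenerate on $L$, we have $\dim Q_X\to\infty$ along $\mathcal X$.

**Step 3: a finitary representation.** By Theorem A, $Q_X=\mathfrak s(G_X)$, and its extremal elements are conjugates of multiples of $e_\theta$. Once $\dim Q_X>248$, the group $G_X$ has type $A$, $B$, $C$ or $D$. Its natural projective representation embeds $Q_X$ in $\mathfrak{pgl}(V_X)$, and $\dim V_X\to\infty$. In this representation, root vectors lift to matrices of rank at most 2.

Write $a\in L$ as a sum of $m$ extremal elements. For all sufficiently large $X$, the image of $a$ in $\mathfrak{pgl}(V_X)$ has a lift $a_X$ of rank at most $2m$. Any two families of lifts of bounded rank eventually agree, because they differ by scalar matrices of bounded rank. Hence $a\mapsto a_X$ eventually respects any given linear combination or bracket.

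Take an ultrafilter on $\mathcal X$ containing all sets $\{X:X\supseteq X_0\}$. Let $K$ be the corresponding ultrapower of $k$, and let $V$ be the ultraproduct of the spaces $V_X$. The map $a\mapsto(a_X)$ is a nonzero homomorphism $L\to\mathfrak{gl}_K(V)$. By Łoś's theorem, its image consists of operators of finite $K$-rank.

This map extends to the simple algebra $L_K$, which is therefore finitary. The field $K$ is algebraically closed, so $L_K$ is split by Theorem B. ∎

It remains to decide which algebras $\mathfrak l(R)$ occur. For a split algebra, define $r$ as follows:

- $r=1$ in case (I), and in case (II) when $B$ is alternating and $p\neq2$;
- $r=2$ when $B$ is symmetric, which includes every form when $p=2$.

**Lemma 6.2.** *The extremal elements of a split algebra $\mathfrak l$ are exactly the elements $x\in\delta(A)$ of rank $r$ with $x^2=0$. They are all pure.*

*Proof.* Let $x\in\delta(A)$ have rank $n$. The trace of an element $c\in A$ can be changed without changing $xcx$. Hence
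$$x\,\mathfrak l\,x=\delta(xA_0x)=\delta(xAx).$$
This space has dimension $n^2$ in case (I), dimension $n(n+1)/2$ if $B$ is alternating and $p\neq2$, and dimension $n(n-1)/2$ if $B$ is symmetric. In the last case $\delta(A)$ consists of alternating tensors, so $n$ is even.

Suppose that $x$ is extremal. By (E1) and (E3), the operators $(\operatorname{ad}x)^2$ and $\operatorname{ad}x\operatorname{ad}y\operatorname{ad}x+g_x(y)\operatorname{ad}x$ have finite rank. Lemma 3.1 gives

$$x^2=0,\qquad xyx=-g_x(y)x\quad(y\in\mathfrak l).\tag{11}$$

The dimension formulas force $n=r$. Then $x\mathfrak lx\ne0$, so (11) cannot hold with $g_x=0$. Thus $x$ is pure.

Conversely, suppose that $n=r$ and $x^2=0$. Then $x=\delta(v\otimes\varphi)$ with $v\in xV$ and $\varphi\in\Pi x$. So $\varphi(v)=0$ and $x\in\mathfrak l$. Moreover, $x$ spans the line $x\mathfrak lx$. Thus (11) defines a linear form $g_x$, and expanding the commutators gives (E1) and (E2). ∎

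### Every algebra is on the list

Let $L=\mathfrak l(R)$ be as in Proposition 6.1. Let $d$ be the degree of $D$ over its centre, and let $x\in L$ be extremal of $D$-rank $m$. In the split algebra $L_k$, the element $x$ has rank $md$. Lemma 6.2 gives
$$md=r\le2,\qquad x^2=0.$$

If $L=\mathfrak{fsl}(V,\Pi)$, then $r=1$, so $D=F$. This is (a).

Otherwise $L=\mathfrak l(V,h)$. Since $x^*=-x$, the space $xV$ is totally isotropic of dimension $m$.

Suppose that the involution is nontrivial on the centre of $D$. Then $L_k$ has type (I), so $d=m=1$. Thus $D$ is a separable quadratic extension of $F$. After rescaling, $h$ is skew-hermitian, and it is automatically trace-valued. This is (b).

In the remaining cases, $D$ is $F$ or a quaternion division $F$-algebra, and $L_k$ has type (II), with form $B$. After rescaling $h$, we may assume that the involution of $D$ is the standard one.

Let $p\neq2$. If $D=F$, then $h$ is alternating, or $h$ is symmetric and $m=2$. These are (b) and (c). If $D$ is quaternion, then $r=2$, so the adjoint involution is orthogonal. This means that $h$ is skew-hermitian [KMRT, 4.2], which is (b).

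Let $p=2$. The vectors with $B(v,v)=0$ form a subspace of the natural module of $L_k$. This subspace contains the image of every extremal element. These elements generate $L_k$, which acts irreducibly, so the subspace is the whole module. Thus $B$ is alternating and the adjoint involution is symplectic. This means that $h$ is trace-valued [KMRT, 4.2], which is again (b).

### Every algebra on the list occurs

All the listed algebras are simple by Theorem B. In case (a), the traceless rank one operators are extremal by Lemma 6.2. They generate a full subalgebra, which is $L$ by Lemma 2.1.

In cases (b) and (c), fix a totally isotropic subspace $W\subseteq V$ of $D$-dimension $r/d$. Consider the finite-dimensional nondegenerate subspaces $V_0\supseteq W$ with $\dim_DV_0\ge9$ such that

- $p\nmid\dim_DV_0$, if $D$ is a quadratic extension and $p>0$;
- $d\dim_DV_0\equiv2\pmod4$, if $p=2$ and $D$ has centre $F$.

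Every finite-dimensional subspace lies in such a $V_0$, since one can adjoin orthogonal anisotropic lines or, for alternating forms, hyperbolic planes. So $L$ is the union of the subalgebras $L_0=\mathfrak l(\operatorname{End}_DV_0)$.

Let $G_0=\operatorname{Aut}(\operatorname{End}_DV_0,*)^\circ$, an adjoint absolutely simple group. Over $k$, the algebra $L_0$ is one of

- $\mathfrak{sl}_n$;
- $\mathfrak{sp}_n$ or $\mathfrak{so}_n$, with $p\ne2$;
- the subalgebra of $\mathfrak{sp}_n$ generated by the short root vectors, with $p=2$.

The conditions on $\dim V_0$ ensure that $L_0$ contains no nonzero scalar matrix. Hence $L_0\cong\mathfrak s(G_0)$.

The stabilizer of $W$ is a parabolic $F$-subgroup of $G_0$ of type $\theta$. By §5, $L_0$ is spanned by $F$-rational highest weight vectors. Over $k$ these have square zero and rank $r$, so they are extremal in $L_k$ by Lemma 6.2. By (11), their forms $g_x$ take values in $F$ on $L$. Hence they are extremal in $L$, and $L$ is spanned by extremal elements. ∎

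**Remark.** Let $F=k$ have characteristic 2, and let $B$ be symmetric but not alternating. The arguments above show that $\mathfrak l(V,B)$ is simple and finitary and contains pure extremal elements, but is not generated by them. So in characteristic 2, "generated by" in Theorem C cannot be weakened to "containing".

## References

- **[Ba]** A. A. Baranov, *Finitary simple Lie algebras*, J. Algebra 219 (1999), 299–329.
- **[BS]** A. A. Baranov, H. Strade, *Finitary Lie algebras*, J. Algebra 254 (2002), 173–211.
- **[BMM]** K. I. Beidar, W. S. Martindale III, A. V. Mikhalev, *Rings with Generalized Identities*, Dekker, 1996.
- **[Bo]** A. Borel, *Linear Algebraic Groups*, 2nd ed., Springer, 1991.
- **[CI1]** A. M. Cohen, G. Ivanyos, *Root filtration spaces from Lie algebras and abstract root groups*, J. Algebra 300 (2006).
- **[CI2]** A. M. Cohen, G. Ivanyos, *Root shadow spaces*, European J. Combin. 28 (2007).
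- **[CIR]** A. M. Cohen, G. Ivanyos, D. Roozemond, *Simple Lie algebras having extremal elements*, arXiv:0711.4268.
- **[CSUW]** A. M. Cohen, A. Steinbach, R. Ushirobira, D. Wales, *Lie algebras generated by extremal elements*, J. Algebra 236 (2001).
- **[CF1]** H. Cuypers, Y. Fleischmann, *A geometric characterization of the classical Lie algebras*, arXiv:1707.02084.
- **[CF2]** H. Cuypers, Y. Fleischmann, *A geometric characterization of the symplectic Lie algebra*, arXiv:1707.02095.
- **[CM]** H. Cuypers, J. Meulewaeter, *Extremal elements in Lie algebras, buildings and structurable algebras*, J. Algebra 580 (2021).
- **[CO]** H. Cuypers, M. Oostendorp, *A geometric characterization of the finitary special linear and unitary Lie algebras*, arXiv, 2021.
- **[CRS]** H. Cuypers, K. Roberts, S. Shpectorov, *Recovering the Lie algebra from its extremal geometry*, arXiv:1410.5937.
- **[DM]** T. De Medts, J. Meulewaeter, *5×5-graded Lie algebras, cubic norm structures and quadrangular algebras*, arXiv:2407.10672.
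- **[DFGG]** C. Draper, A. Fernández López, E. García, M. Gómez Lozano, *The socle of a nondegenerate Lie algebra*, J. Algebra 319 (2008).
- **[Ha]** J. I. Hall, *Periodic simple groups of finitary linear transformations*, Ann. of Math. 163 (2006).
- **[Ho]** G. M. D. Hogeweij, *Almost-classical Lie algebras I, II*, Indag. Math. 44 (1982).
- **[J]** N. Jacobson, *Structure of Rings*, AMS, 1964.
- **[KMRT]** M.-A. Knus, A. Merkurjev, M. Rost, J.-P. Tignol, *The Book of Involutions*, AMS, 1998.
- **[Pr]** A. A. Premet, *Lie algebras without strong degeneration*, Math. USSR-Sb. 57 (1987).
- **[St1]** R. Steinberg, *Automorphisms of classical Lie algebras*, Pacific J. Math. 11 (1961).
- **[St2]** R. Steinberg, *Representations of algebraic groups*, Nagoya Math. J. 22 (1963).
- **[ZK]** E. I. Zelmanov, A. I. Kostrikin, *A theorem on sandwich algebras*, Trudy Mat. Inst. Steklov 183 (1990).
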